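\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\let\epsilon=\varepsilon
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\sD}{\mathscr D}\newcommand{\sfb}{\mathsf b}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title[Localization at fixed moir\'e length]{Localization at fixed moir\'e
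length and its breakdown at equal tunneling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirac-Harper model of Timmel and Mele describes a strained honeycomb
bilayer by a matrix-valued quasi-periodic operator. Becker, Ge and Wittsten
proved Anderson localization for strong, unequal tunneling amplitudes after
removing an unspecified null set of moir\'e lengths, and asked what happens for
equal amplitudes. We prove Anderson and dynamical localization for \emph{every}
Diophantine length and almost every phase. For equal amplitudes the statement
is false: at two values of the transverse momentum, at least one eighth of the
states lie in the continuous spectrum at every coupling. At strong coupling,
localization survives away from two explicit energy windows. Our method removes
double resonances by continuing them in the complex energy to infinity. For
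scalar trigonometric polynomial potentials it gives localization at every
Diophantine frequency wherever the Lyapunov exponent is positive.
\end{abstract}

\maketitle

\section{Introduction}

Two honeycomb lattices that are stacked and strained against each other can
form a moir\'e pattern that varies in one direction only. Timmel and Mele
\cite{TM} proposed a tight-binding model for such a bilayer. At each transverse
quasi-momentum it is a block Jacobi operator on $\ZZ$ whose frequency is the
reciprocal of the moir\'e length. Strain sets this length and pressure sets the
coupling between the layers. It is natural to ask whether, at a given length,
strong coupling makes the bilayer an insulator.

Becker, Ge and Wittsten \cite[Theorem 1]{BGW} proved localization at strong
coupling, for a fixed phase and almost every length, provided that the two
tunneling amplitudes differ. They left open the case of equal amplitudes, which
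is the model of \cite{TM}. Their proof builds on Bourgain and Goldstein
\cite{BG} and Klein \cite{K}. Han and Schlag \cite{HS} then obtained
localization for almost every frequency from positivity of the Lyapunov
exponents alone. (As noted in \cite{BGW}, their application to equal amplitudes
concerns a different tunneling potential.) These arguments discard a set of
frequencies that is not explicit, so they decide nothing at a given length.

Localization at a fixed Diophantine frequency is known when the acceleration is
as small as symmetry allows \cite{J,GJ,HS}. For general scalar potentials,
Eliasson \cite{El} proved pure point spectrum at large coupling, and
exponential localization was recently obtained by Wang, You and Zhou
\cite{WYZ}, Cao, Shi and Zhang \cite{CSZ}, and Li, Wang, You and Zhou
\cite{LWYZ}. These results are perturbative, with a threshold that depends on
the frequency. The bilayer is matrix-valued and has overlapping bands. In its
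chiral limit two bands are even translates of each other to leading order.

\smallsection{Notation}
We write $\TT=\RR/\ZZ$, $e(x)=e^{2\pi ix}$ and
$(\Delta\psi)_n=\psi_{n+1}+\psi_{n-1}$. The Pauli matrices are
$\sigma_1,\sigma_2,\sigma_3$, and $\DD(\zeta,r)$ is a disc in $\CC$. Intervals
called $J$ are intervals of integers. Positive constants $c,C$ may change from
line to line.

\subsection{Main results and organization of the article}

Let $\alpha$ be the reciprocal moir\'e length and
$U(x)=\frac13(1+2\cos2\pi x)$. The Dirac-Harper Hamiltonian of \cite{BGW} acts
on $\ell^2(\ZZ;\CC^4)$ as
\begin{equation}\label{eq:DH}
H(\vartheta)=\begin{pmatrix}D_\theta&W\\W^\intercal&D_\theta\end{pmatrix},\qquad
D_\theta=\begin{pmatrix}0&1+e(-\theta)\Delta\\1+e(\theta)\Delta&0\end{pmatrix},
\end{equation}
where $W$ multiplies $\psi_n$ by $W(\vartheta+n\alpha)$, with
\[
W(x)=\begin{pmatrix}w_0U(x-\phi\alpha)&w_1U(x+\frac13)\\
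w_1U(x-\frac13)&w_0U(x+\phi\alpha)\end{pmatrix}.
\]
Here $\theta$ is the transverse quasi-momentum, $\vartheta$ is the phase, and
$w_0,w_1\ge0$ are the tunneling amplitudes. The physical value of the auxiliary
parameter $\phi$ is $0$. By the \emph{Timmel-Mele model} we mean $\phi=0$ and
$w_0=w_1=w>0$. As in \cite{BGW}, $\alpha$ is \emph{Diophantine} if
$\operatorname{dist}(j\alpha,\ZZ)\ge cj^{-2}$ for all integers $j\neq0$.

\begin{defi}\label{def:loc}
The family $H(\vartheta)$ is \emph{localized} on a compact set $I\subset\RR$ if
the following hold for some $c>0$.
\begin{itemize}
\item[(i)] There is a set $\mathcal E$ of Hausdorff dimension zero such that,
for every $\vartheta$ and every $E\in I\setminus\mathcal E$, each polynomially
bounded solution of $H(\vartheta)\psi=E\psi$ is $O(e^{-c|n|})$.
\item[(ii)] For almost every $\vartheta$, the spectrum in $I$ is pure point,
the eigenfunctions are $O(e^{-c|n|})$, and
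$\sup_t\|(e^{-itH}1_I(H))(n,j)\|\le C_{\vartheta,j}e^{-c|n|}$ for all
$n,j\in\ZZ$.
\end{itemize}
\end{defi}

For unequal amplitudes and strong coupling, we prove that the whole spectrum is
localized for every Diophantine $\alpha$ and every $\theta$, see Theorem
\ref{theo:unequal}. When $\phi=0$ the threshold does not depend on $\alpha$.
Compared with \cite{BGW}, the exceptional set has moved from the length to the
phase. Some phases must be excluded: for $w_1=\theta=\phi=0$ the Hamiltonian is
a direct sum of almost Mathieu operators, which have no eigenvalues for a dense
set of phases \cite{JS}.

For the Timmel-Mele model the answer involves the two \emph{windows}
\begin{equation}\label{eq:windows}
I_\pm=\pm w+\big[2-4|c_\theta|,\,2+4|c_\theta|\big],\qquad
c_\theta=\cos2\pi\theta .
\end{equation}
At strong coupling it is localized away from them, see Theorem
\ref{theo:equal}. For $\theta\in\{0,\frac12\}$ they carry continuous spectrum
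at \emph{every} coupling, see Theorem \ref{theo:cont}. Thus \cite[Theorem
1]{BGW} is false for equal amplitudes. We do not determine the spectral type
inside the windows for other $\theta$. We also leave open the countably many
phases excluded in Theorem \ref{theo:cont}, among them $\vartheta=0$.

Both localization theorems follow from a criterion without a small parameter,
Theorem \ref{theo:crit}. The criterion also shows that scalar operators with
trigonometric polynomial potential are localized wherever the Lyapunov exponent
is positive, see Theorem \ref{theo:scalar}. For this class it removes the
large-coupling assumption of \cite{WYZ,CSZ,LWYZ}, although it does not cover
their higher-dimensional lattices or long-range hopping.

As in \cite{BG}, the obstruction to localization is a pair of distant
quasimodes with the same energy. As in \cite{WYZ,LWYZ}, we exclude it by
removing energies on the Aubry dual side, but we use no reducibility. The
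tensor product of the two dual quasimodes solves an equation that does not
contain the phase. If this happened for too many energies, it would propagate
through the complex plane to infinite energy, where an explicit computation
rules it out. Each propagation step weakens the exponential smallness, and we
restore it by passing to a shorter interval. This device is modeled on
Gonchar's uniqueness theorem for rational approximation \cite{Go}.

\smallsection{Outline of article}
\begin{itemize}
\item Section \ref{sec:basic} develops transfer matrices, duality and large
deviations for banded operators with singular hopping.
\item Section \ref{sec:LE} states the two assumptions of the criterion and
verifies them for \eqref{eq:DH}.
\item Section \ref{sec:AL} proves the localization results, Theorems
\ref{theo:unequal}--\ref{theo:crit}.
\item Section \ref{sec:cont} proves the existence of continuous spectrum,
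Theorem \ref{theo:cont}.
\item Section \ref{sec:scalar} treats scalar operators, Theorem
\ref{theo:scalar}.
\end{itemize}

\section{Basic properties of banded quasi-periodic operators}\label{sec:basic}

\subsection{Transfer matrices}
For $a,b\in\CC^{d\times d}$ with $a$ invertible, and $0\le j\le d$, let
\[
\cC^j(a,b)=\det(a)\,{\textstyle\bigwedge^j}(a^{-1}b).
\]
By Cramer's rule its entries are, up to sign, maximal minors of $(a\ b)$. The
definition therefore extends polynomially to all $a$, and it suffices to check
the identities below for invertible $a$. For $a,b$ in a bounded set,
$Y,Y'\in\CC^d$ and $\xi\in\bigwedge^j\CC^d$, we have
\begin{equation}\label{eq:wedge}
\big|\cC^{j+1}(a,b)(Y\wedge\xi)-Y'\wedge\cC^j(a,b)\xi\big|
\le C\,|aY'-bY|\,|\xi| .
\end{equation}
Indeed, the vector on the left is
$\det(a)\,a^{-1}(bY-aY')\wedge\bigwedge^j(a^{-1}b)\xi$, whose coefficients are
again minors.

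A \emph{pencil} is a pair $(a(x),b(x))$ of matrix trigonometric polynomials.
For $J=[n_1,n_2)$ let
$\cC^j_J(x)=\cC^j(x+(n_2-1)\alpha)\cdots\cC^j(x+n_1\alpha)$, and set
\[
L^j(\epsilon)=\lim_{N\to\infty}\frac1N\int_\TT
\log\|\cC^j_{[0,N)}(x+i\epsilon)\|\,dx\in[-\infty,\infty).
\]
This is convex in $\epsilon$. Expressing the norms by singular values shows
that it is concave in $j$, and that
\begin{equation}\label{eq:second}
\|{\textstyle\bigwedge^2}\cC_J^j\|=\|\cC_J^{j-1}\|\,\|\cC_J^{j+1}\|.
\end{equation}

A \emph{banded operator} has the form
$(\cP X)_n=\sum_{|l|\le r}a_l(x+n\alpha)X_{n+l}$, with $d\times d$
trigonometric polynomials $a_l$. Put $Y_n=(X_{n+r-1},\dots,X_{n-r})$. The
companion pencil of $\cP$ has size $2rd$ and is defined by
$a=\diag(a_r,I)$ and $aY_{n+1}-bY_n=((\cP X)_n,0,\dots,0)$. The determinant of
the restriction $\cP_J$ is, up to sign, an entry of $\cC^{rd}_J$. We say that
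$\cP$ \emph{has a gap} if $L^{rd}(0)>L^{rd\pm1}(0)$.

\subsection{Complexification and duality}
The Fourier transform $X\mapsto\sum_nX_ne(nk)$ turns $\cP$ into an operator
$\sum_l\hat a_l(k)z^lT^l$, where $z=e(x)$ and $(T\Psi)(k)=\Psi(k+\alpha)$. For
a rational frequency $p/q$, let $F(x,k)$ be the determinant of $\cP$ on the
sequences with $X_{n+q}=e(-qk)X_n$. By the discrete Fourier transform, it is
also the determinant of $\sum_l\hat a_lz^lT^l$ on the $q$-point orbit of $k$.
For irrational $\alpha$ define
\[
\Phi_{\cP}(\epsilon,\eta)=\lim_{p/q\to\alpha}\frac1q
\int_{\TT^2}\log|F(x+i\epsilon,k+i\eta)|\,dx\,dk ,
\]
where the coefficients of $\cP$ may depend continuously on the frequency. The
next lemma is a form of the multiplicative Jensen formula of \cite{GJYZ}.

\begin{lemm}\label{lem:jensen}
The limit exists, and
\begin{equation}\label{eq:J1}
\Phi_\cP(\epsilon,\eta)=\max_j\{L^j(\epsilon)+2\pi(rd-j)\eta\}.
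\end{equation}
If the Fourier transform of $\cP$ is $P_0(k)-zP_1(k)T$, and $\hat L^j$ are the
exponents of the pencil $(P_1,P_0)$, then also
\begin{equation}\label{eq:J2}
\Phi_\cP(\epsilon,\eta)=\max_j\{\hat L^j(\eta)-2\pi(d-j)\epsilon\}.
\end{equation}
\end{lemm}

\begin{proof}
Let $\mu=e(-qk)$. If $a_r$ is invertible along the orbit, then
$F=\pm\mu^{-rd}\det(\mu-A_q)\prod\det a_r$, where $A_q$ is the product of the
matrices $a^{-1}b$ over a period. Jensen's formula gives
\[
\int_\TT\log|F(x,k+i\eta)|\,dk
=\max_j\{\log\operatorname{spr}\cC^j_{[0,q)}(x)+2\pi q(rd-j)\eta\},
\]
where $\operatorname{spr}$ is the spectral radius. By continuity this holds for
all $a_r$. The expression under the limit is therefore the top Lyapunov
exponent of $\bigoplus_je^{2\pi(rd-j)\eta}\cC^j(\cdot+i\epsilon)$ at frequency
$p/q$. Lyapunov exponents of analytic, possibly singular, cocycles are jointly
continuous in cocycle and frequency at irrational frequencies \cite[Theorem
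1.5]{AJS}. This proves \eqref{eq:J1}. For \eqref{eq:J2}, write
$F=\pm\det(z^q-\hat A_q)\prod\det P_1$, with $\hat A_q$ the product of the
matrices $P_1^{-1}P_0$, and integrate in $x$ first.
\end{proof}

\subsection{Large deviations}\label{sec:LDT}
In this subsection $\alpha$ is Diophantine. We consider banded operators of
fixed range and degree which have a gap and depend in a Lipschitz way on a
parameter in a compact set. All constants are uniform in this parameter and in
$x\in\TT$. Put $\cA=\cC^{rd}$ and $\Lambda=L^{rd}(0)$, and define the
\emph{deficit}
\[
\sD_J=|J|\Lambda-\log\|\cA_J(x)\| .
\]
By \eqref{eq:second}, the top exponent of $\cA$ is simple.

We use two results of Duarte and Klein. The first is \cite[Theorems 1.1 and
1.2]{DK19}. Near an analytic, possibly singular, cocycle with simple top
exponent, that exponent has a modulus of continuity $Ce^{-c(\log1/h)^b}$.
Moreover, with $\Lambda_\ell=\frac1\ell\int\log\|\cA_{[0,\ell)}\|$, there are
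$a,b\in(0,1)$ such that, locally uniformly and for large $\ell$,
\begin{equation}\label{eq:LDT}
\big|\{x:|\tfrac1\ell\log\|\cA_{[0,\ell)}(x)\|-\Lambda_\ell|>\ell^{-a}\}\big|
<e^{-\ell^b}.
\end{equation}
The second is the avalanche principle \cite{GS}, in the form \cite[Proposition
2.42]{DK16}. Write $s_1\ge s_2\ge\dots$ for singular values. If
$s_2(g_i)<\varkappa s_1(g_i)$, $\|g_{i+1}g_i\|>\beta\|g_{i+1}\|\|g_i\|$ and
$\varkappa<c\beta^4$, then
\begin{equation}\label{eq:AP}
\Big|\log\|g_p\cdots g_1\|-\sum_{i<p}\log\|g_{i+1}g_i\|
+\sum_{1<i<p}\log\|g_i\|\Big|\le Cp\varkappa\beta^{-4}.
\end{equation}
Both results are stated for real matrices, the second with $\beta^2$ for
$\beta^4$. We apply them to the second exterior power of the realification,
whose two largest singular values are $s_1^2$ and $s_1s_2$.

\begin{lemm}\label{lem:LDT}
There are $g,\tau>0$ with the following properties.
\begin{itemize}
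\item[(i)] $\Lambda$ has modulus of continuity
$\omega(h)=C\exp(-(\log1/h)^\tau)$ in the parameter.
\item[(ii)] $\|\cC_J^{rd\pm1}\|\le Ce^{(\Lambda-g)|J|}$ and
$\sD_J\ge-C|J|^{1-\tau}$ for every $J$.
\item[(iii)] For large $\ell$, at most $C\ell$ of any $\ell^3$ consecutive
translates of $[0,\ell)$ have $|\sD|>C\ell^{1-\tau}$.
\end{itemize}
\end{lemm}

\begin{proof}
Part (i) was just quoted. Since $\Lambda$ is continuous, subadditivity, unique
ergodicity and compactness give the first bound in (ii), and show that
$\Lambda_\ell\to\Lambda$ uniformly.

Let $p\in\{\ell,\ell^3\}$. Choose $x$ outside the sets \eqref{eq:LDT} for
$[0,p\ell)$ and for all its subintervals of lengths $\ell$ and $2\ell$. By
\eqref{eq:second}, the avalanche principle applies with
$\varkappa=e^{-2g\ell+o(\ell)}$ and $\beta=e^{-o(\ell)}$. It gives
$|\Lambda_{p\ell}+\Lambda_\ell-2\Lambda_{2\ell}|\le C\ell^{-a}$, and hence
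$|\Lambda_{\ell^2}-\Lambda_{\ell^4}|\le C\ell^{-a}$. Iterating and using
subadditivity, we get $0\le\Lambda_N-\Lambda\le CN^{-a/4}$. So \eqref{eq:LDT}
holds with $\Lambda$ for $\Lambda_\ell$ and $C\ell^{-a/4}$ for $\ell^{-a}$.

The squared Hilbert-Schmidt norm of $\cA_{[0,\ell)}$ is a trigonometric
polynomial of degree $O(\ell)$. Hence the set where
$|\sD_{[0,\ell)}|>C\ell^{1-a/4}$ is covered by $O(\ell)$ intervals of length at
most $e^{-\ell^b}$. By the Diophantine condition each contains at most one of
$\ell^3$ consecutive points of an orbit. This proves (iii). Finally,
\[
\log\|\cA_{[0,N)}\|\le C\ell+\frac1\ell\sum_{0\le j\le N-\ell}
\log\|\cA_{[j,j+\ell)}\| .
\]
With $\ell=\lfloor\sqrt N\rfloor$, (iii) gives the second bound in (ii), after
decreasing $\tau$.
\end{proof}

An approximate solution with an interior peak forces a deficit.

\begin{lemm}\label{lem:bump}
For every sequence $X$ and every $J=[n-N,n+N)$,
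\[
|Y_n|\le e^{\sD_J+CN^{1-\tau}}\Big(e^{-gN}(|Y_{n-N}|+|Y_{n+N}|)
+\max_{j\in J}|(\cP X)_j|\Big),
\]
provided $\cA_J\neq0$.
\end{lemm}

\begin{proof}
Take $n=0$ and $|Y_0|=1$. Let $\gamma$ denote the bracket, and write
$G=e^{N\Lambda+CN^{1-\tau}}$. For a unit vector $\xi$ put
$\xi_0=\cA_{[-N,0)}\xi$. Summing \eqref{eq:wedge} along $[-N,0)$ compares
$Y_0\wedge\xi_0$ with $\cC^{rd+1}_{[-N,0)}(Y_{-N}\wedge\xi)$. By Lemma
\ref{lem:LDT}(ii) this gives $|Y_0\wedge\xi_0|\le G\gamma$. We may therefore
write $\xi_0=Y_0\wedge\xi'+\xi''$ with $|\xi'|\le G$ and $|\xi''|\le G\gamma$.
Summing \eqref{eq:wedge} along $[0,N)$ compares $\cA_{[0,N)}(Y_0\wedge\xi')$
with $Y_N\wedge\cC^{rd-1}_{[0,N)}\xi'$, and bounds it by $G^2\gamma$. Thus
$\|\cA_J\|\le2G^2\gamma$, which is the claim.
\end{proof}

A weak deficit on a long interval comes from a strong deficit on a short one.
The reason is that only boundedly many regions can be resonant, a fact also
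used in \cite{HSY}.

\begin{lemm}\label{lem:renew}
There are $c_0,C_0>0$ such that the following holds for large $\ell$. If
$2\ell\le|J|\le\ell^2$ and $\sD_J\ge C_0(\ell+|J|\ell^{-\tau})$, then
$\sD_{J'}\ge c_0\ell$ for one of the intervals $J'=[j\ell,(j+3)\ell)$ that meet
$J$.
\end{lemm}

\begin{proof}
By submultiplicativity and Lemma \ref{lem:LDT}(ii),
\begin{equation}\label{eq:mono}
\sD_{J_1}\le\sD_{J_2}+C|J_2\setminus J_1|^{1-\tau}
\qquad\text{for }J_1\subset J_2 .
\end{equation}
Let $c_0=g/20$ and suppose the conclusion fails. Then every interval of length
$\ell$ or $2\ell$ that meets $J$ has deficit at most $2c_0\ell$. Cover $J$ by
consecutive intervals $J_1,\dots,J_p$ of length $\ell$ that meet it. There are
$\ell$ such coverings. By Lemma \ref{lem:LDT}(iii), for one of them all but $C$
of the unions $J_i\cup J_{i+1}$ have deficit at most $C\ell^{1-\tau}$. The
matrices $g_i=\cA_{J_i}$ satisfy the hypotheses of \eqref{eq:AP} with
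$\varkappa=Ce^{(4c_0-2g)\ell}$ and $\beta=e^{-3c_0\ell}$. Hence
\[
\sD_{J_1\cup\dots\cup J_p}\le\sum_{i<p}\sD_{J_i\cup J_{i+1}}
-\sum_{1<i<p}\sD_{J_i}+1\le C\ell+Cp\ell^{1-\tau}.
\]
By \eqref{eq:mono}, this contradicts the hypothesis if $C_0$ is large.
\end{proof}

\section{Lyapunov exponents of the Dirac-Harper model}\label{sec:LE}

Our criterion concerns operators on $\ell^2(\ZZ;\CC^m)$ of the form
\begin{equation}\label{eq:general}
\begin{gathered}
(H(\vartheta)\psi)_n=B\psi_{n+1}+B^*\psi_{n-1}+V(\vartheta+n\alpha)\psi_n,\\
V(x)=V_0+e(x)V_++e(-x)V_-,
\end{gathered}
\end{equation}
with $|\det B|=1$, $V_0=V_0^*$ and $V_-=V_+^*$. For \eqref{eq:DH} we have
$m=4$ and $B=B^*=B^{-1}$, and $V_0$ includes the on-site part of $D_\theta$.
The exponent $L^j(\epsilon)$ of $H-E$ is the sum of the $j$ largest Lyapunov
exponents of the usual transfer matrix $A(\cdot+i\epsilon)$.

\begin{assumption}\label{ass:gap}
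The set $\Omega\subset\CC$ is open, connected, invariant under conjugation, and
has bounded complement. For each $E\in\Omega$,
$\inf_{\epsilon\in\RR}\big(L^m(\epsilon)-L^{m\pm1}(\epsilon)\big)>0$.
\end{assumption}

Call $y\in\CC$ \emph{tame} if $|y-e(j\alpha)|\ge e^{-\sqrt{|j|}}$ for all large
$|j|$. For Diophantine $\alpha$, this holds if $|y|\ne1$, or if a positive
power of $y$ lies in $e(\alpha\ZZ)$.

\begin{assumption}\label{ass:inf}
One of the following holds.
\begin{itemize}
\item[(a)] $V_+$ is invertible, and all quotients of its eigenvalues are tame.
\item[(b)] $m=4$ and $V_+$ has four distinct eigenvalues
$\lambda_a\in\{\pm\lambda,\pm\bar\lambda\}$. With $\Pi_a$ its eigenprojections,
the four numbers $\mu_a=\tr(\Pi_aV_0)$ are distinct.
\item[(c)] $H$ is the Timmel-Mele model, and $\Omega$ does not meet $I_\pm$.
\end{itemize}
\end{assumption}

\subsection{Unequal amplitudes}

\begin{prop}\label{prop:unequal}
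Let $(w_0,w_1)=\rho(\kappa_0,\kappa_1)$ with $\kappa_0\ne\kappa_1$, and let
$\alpha$ be Diophantine. Suppose that $\phi\in\mathbb Q$ or
$\kappa_1\cos(2\pi\phi\alpha)\neq0$. If $\rho$ exceeds a threshold depending
only on $\kappa_0,\kappa_1$ and $\phi\alpha$, then Assumptions \ref{ass:gap}
and \ref{ass:inf} hold with $\Omega=\CC$.
\end{prop}

\begin{proof}
Let $\Theta=|E|+\rho e^{2\pi|\epsilon|}$. Since $\|A^{\pm1}\|\le C\Theta$ and
$|\det A|=1$, both $L^3$ and $L^5$ are at most $3\log\Theta+C$. The determinant
of $(H-E)_{[0,N)}$ is a Laurent polynomial in $z$ of degree $4N$. Its extreme
coefficients have modulus $|\det V_+|^N=|(w_0^2-w_1^2)/9|^{2N}$. Herman's
subharmonicity argument \cite{He} gives
$L^4\ge4\log(\rho e^{2\pi|\epsilon|})-C$. If
$|E|\ge C\rho e^{2\pi|\epsilon|}$, the determinant is at least $(|E|/2)^{4N}$
in modulus. Thus $L^4\ge4\log\Theta-C$ in all cases, and the infimum in
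Assumption \ref{ass:gap} is at least $\log\rho-C$.

For Assumption \ref{ass:inf}, put $\beta=2\pi\phi\alpha$ and consider the
tunneling potential alone, with $\rho=1$. Its eigenvalues solve
$E^4-E^2\tr WW^\intercal+(\det W)^2=0$. As $z\to\infty$,
\[
9\tr WW^\intercal=p_0z^2+2p_1z+O(1),\qquad 9\det W=q_0z^2+q_1z+O(1),
\]
where
\[
p_0=2\kappa_0^2\cos2\beta-\kappa_1^2,\quad p_1=2\kappa_0^2\cos\beta-\kappa_1^2,
\quad q_0=\kappa_0^2-\kappa_1^2,\quad q_1=2\kappa_0^2\cos\beta+\kappa_1^2 .
\]
So the eigenvalues of $V_+$ are $\rho\lambda/3$, with
$\lambda^4-p_0\lambda^2+q_0^2=0$. If $|p_0|\ge2|q_0|$, their quotients are real
and hence tame. Otherwise $\lambda=\pm|q_0|^{1/2}e^{\pm i\chi}$, with
$\cos2\chi=p_0/(2|q_0|)$ and $\sin2\chi\ne0$. If $\kappa_0=0$, then
$\cos2\chi=-\frac12$. If $\kappa_1=0$, then $\cos2\chi=\cos2\beta$ and $\phi$
is rational. In both cases (a) holds.

In the remaining case $\kappa_0\kappa_1\cos\beta\neq0$, because $\cos\beta\ne0$
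for rational $\phi$. Inserting $3E=\lambda z+\mu+O(1/z)$ with
$\lambda=|q_0|^{1/2}e^{i\chi}$, we find
\[
\mu=\frac{p_1\lambda^2-q_0q_1}{\lambda(2\lambda^2-p_0)}
=\frac{p_1e^{i\chi}-\sgn(q_0)q_1e^{-i\chi}}{2i|q_0|^{1/2}\sin2\chi}.
\]
Since $p_1+q_1=4\kappa_0^2\cos\beta$ and $p_1-q_1=-2\kappa_1^2$ are nonzero,
$\mu$ is neither real nor purely imaginary. The numbers $\mu_a$ equal
$\pm\rho\mu/3+O(1)$ and $\pm\rho\bar\mu/3+O(1)$. Hence (b) holds for large
$\rho$.
\end{proof}

\subsection{Equal amplitudes}
In the Timmel-Mele model, apply $\sigma_1$ to the second layer and pass to the
sum and difference of the layers. With $K=1+c_\theta\Delta$ and
$s_\theta=\sin2\pi\theta$, this gives
\begin{equation}\label{eq:TM}
H=\begin{pmatrix}K\sigma_1+wM&s_\theta\Delta\sigma_2\\
s_\theta\Delta\sigma_2&K\sigma_1-wM\end{pmatrix},\qquad
M(x)=\begin{pmatrix}U(x+\frac13)&U(x)\\U(x)&U(x-\frac13)\end{pmatrix}.
\end{equation}
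We need two expressions for $M$:
\begin{equation}\label{eq:M}
M=\tfrac13(I+\sigma_1+z\,uu^\intercal+z^{-1}\bar u\bar u^\intercal)
=I-vv^\intercal,
\end{equation}
where $u=(e^{i\pi/3},e^{-i\pi/3})^\intercal$ and
$v(x)=\frac2{\sqrt3}(\sin(\pi x+\frac\pi3),\sin(\pi x-\frac\pi3))^\intercal$.
In particular $V_+=\frac w3\sigma_3\otimes uu^\intercal$ has rank two. The
vector $f=(e^{-i\pi/3},-e^{i\pi/3})^\intercal$ satisfies
\[
u^\intercal f=0,\quad u^\intercal u=f^\intercal f=-1,\quad
f^\intercal\sigma_1f=-2,\quad f^\intercal\sigma_2f=0 .
\]
Let $\pi_1=I_2\otimes\bar f^\intercal$ and $\pi_2=I_2\otimes f^\intercal$. Then
$\pi_1V_-=\pi_2V_+=0$. Writing $H^0$ for $H$ without the terms $V_\pm$, we have
\begin{equation}\label{eq:compress}
\pi_j(H^0-E)\pi_j^\intercal=\diag(E-w-2K,\,E+w-2K),\qquad j=1,2.
\end{equation}
The windows \eqref{eq:windows} are the spectra of $\pm w+2K$.

\begin{prop}\label{prop:equal}
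Let $\delta>0$. If $w$ exceeds a threshold depending only on $\delta$, the
Timmel-Mele model satisfies Assumption \ref{ass:gap} with
$\Omega=\{E:\operatorname{dist}(E,I_+\cup I_-)>\delta\}$.
\end{prop}

\begin{proof}
Compute the determinant of $(H-E)_{[0,N)}$ in the basis $u,f$. It has degree
$2N$ in $z$ and in $z^{-1}$. By \eqref{eq:compress}, its extreme coefficients
have modulus $(w/3)^{2N}\prod_\pm|\det(E\mp w-2K)_{[0,N)}|$. Herman's argument
gives
\begin{equation}\label{eq:herman}
e^{L^4(\epsilon)}\ge(w/3)^2e^{4\pi|\epsilon|}\,|\gamma(E-w)\gamma(E+w)|,
\end{equation}
where $\gamma(E')$ is the larger root of
$\gamma^2-(E'-2)\gamma+4c_\theta^2=0$. We have $|\gamma(E')|\ge|E'|-C$. The
distance from $E'$ to $[2-4|c_\theta|,2+4|c_\theta|]$ is at most
$2(|\gamma|-2|c_\theta|)$, so $|\gamma(E\mp w)|\ge2|c_\theta|+\delta/2$ on
$\Omega$.

Let $\delta'>0$ be small, and suppose first that $|E-w|\le\delta'w$. For large
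$w$, \eqref{eq:herman} gives
\[
e^{L^4(\epsilon)}\ge(1-\delta')\,w^3e^{4\pi|\epsilon|}(4|c_\theta|+\delta)/9 .
\]
As $(1/w,E/w)\to(0,1)$, the matrix $A/w$ tends to $\diag(G,0)$ with
$G=B\diag(I-M,I+M)$. The norm of the third exterior power of a $4\times4$
matrix is the norm of its adjugate. With $\tilde v=(v_2,-v_1)^\intercal$,
\[
\operatorname{adj}G=\diag\big(2(1-U)\tilde v\tilde v^\intercal,0\big)B,
\]
and the upper left block of $B$ is $c_\theta\sigma_1$. Moreover,
\[
|\tilde v(x)^\intercal\sigma_1\tilde v(x+\alpha)|
=\tfrac23|\cos\pi\alpha+2\cos(2\pi x+\pi\alpha)| .
\]
The logarithm of this function has mean $\log\frac23$, and so does
$\log|2(1-U)|$. The product $G_N$ of $N$ consecutive factors $G$ therefore
satisfies
$\exp\int\log\|\bigwedge^3G_N\|\le C(4|c_\theta|/9)^{N-1}$, for all $\alpha$
and $\theta$. Fix a large $N$. By subadditivity, upper semicontinuity and
compactness in $(\alpha,\theta)$,
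\[
e^{L^3(0)}\le w^3(4|c_\theta|+\delta/2)/9
\]
once $\delta'$ is small and $w$ is large. Since $V_\pm$ have rank two,
$\bigwedge^3A$ has degree at most two in $z$ and in $z^{-1}$. Convexity gives
$L^3(\epsilon)\le L^3(0)+4\pi|\epsilon|$. The same bounds hold for $L^5$,
because the inverse cocycle is conjugate to the cocycle with frequency
$-\alpha$. For small $\delta'$ this proves the required inequality. The case
$|E+w|\le\delta'w$ is symmetric.

Now suppose $|E\mp w|>\delta'w$, and put $\Theta=|E|+we^{2\pi|\epsilon|}$. By
\eqref{eq:herman}, and by the bound $(|E|/2)^{4N}$ for large $E$ used above,
$e^{L^4}\ge c\,\Theta^2(|E|+w)^2$. Each of $A^{\pm1}$ is a matrix of rank two
and norm $O(\Theta)$ plus a matrix of norm $O(|E|+w)$. Hence $e^{L^3}$ and
$e^{L^5}$ are at most $C\Theta^2(|E|+w)$, and the infimum is at least
$\log w-C$.
\end{proof}

\section{Diophantine moir\'e lengths and Anderson localization}\label{sec:AL}

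Throughout this section $\alpha$ is a fixed Diophantine number. Our main
results are the following, with localization understood as in Definition
\ref{def:loc}.

\begin{theo}\label{theo:unequal}
Let $(w_0,w_1)=\rho(\kappa_0,\kappa_1)$ with $\kappa_0,\kappa_1\ge0$ and
$\kappa_0\ne\kappa_1$. Suppose that $\phi$ is rational, or that
$\kappa_1\cos(2\pi\phi\alpha)\neq0$. There is $\rho_0$, depending only on
$\kappa_0,\kappa_1$ and $\phi\alpha$, such that for all $\rho\ge\rho_0$ and all
$\theta$ the Hamiltonian \eqref{eq:DH} is localized on its whole spectrum.
\end{theo}

\begin{theo}\label{theo:equal}
For each $\delta>0$ there is $w_\delta$, independent of $\alpha$ and $\theta$,
such that for $w\ge w_\delta$ the Timmel-Mele model is localized on every
compact set at distance more than $\delta$ from $I_+\cup I_-$.
\end{theo}

By Propositions \ref{prop:unequal} and \ref{prop:equal}, both follow from the
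next theorem, whose proof occupies the rest of the section.

\begin{theo}\label{theo:crit}
Under Assumptions \ref{ass:gap} and \ref{ass:inf}, the operator
\eqref{eq:general} is localized on every compact set $I\subset\Omega\cap\RR$.
\end{theo}

\subsection{Preliminaries}
It suffices to treat a compact interval $I$. Fix a real $E_0\notin I$ and put
\[
\zeta=(E-E_0)^{-1},\qquad
Z=\{0\}\cup\{(E-E_0)^{-1}:E\in\Omega,\ E\ne E_0\}.
\]
The set $Z$ is open and connected. Let $D(k)=Be(-k)+B^*e(k)$ and
$Q(k)=I+\zeta(E_0-V_0-D(k))$. The Fourier transform of $\zeta(E-H)\psi$ is
\[
Q\Psi-\zeta zV_+T\Psi-\zeta z^{-1}V_-T^{-1}\Psi,\qquad z=e(\vartheta).
\]
We rewrite the eigenvalue equation as a first order system
\begin{equation}\label{eq:pencil}
P_0\Xi=zP_1T\Xi,\qquad P_0=\begin{pmatrix}R_1\\\zeta S_2\end{pmatrix},\quad
P_1=\begin{pmatrix}\zeta S_1\\R_2\end{pmatrix}.
\end{equation}
In cases (a) and (b) we take $\Xi=(\Psi,\zeta z^{-1}T^{-1}\Psi)$ and
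\[
R_1=(Q,-V_-),\quad S_1=(V_+,0),\quad S_2=(I,0),\quad R_2=(0,I).
\]
In case (c) we take $\Xi=\Psi$ and
\[
R_1=\pi_1Q(k),\quad S_1=\pi_1V_+,\quad S_2=\pi_2V_-,\quad
R_2=\pi_2Q(k+\alpha).
\]
For $E\in I$ we have $\|\Xi\|\asymp\|\psi\|$ and
$\|P_0\Xi-zP_1T\Xi\|\le C\|(H-E)\psi\|$. For $\zeta\neq0$, the operator
$P_0-zP_1T$ is obtained from $H-E$ by invertible constant factors, factors $zT$
and, in cases (a) and (b), a Schur complement. Hence their functions $\Phi$
differ by a term independent of $\eta$. For $\zeta\in Z\setminus\{0\}$ the
matrices $P_0,P_1$ are invertible for real $k$. In case (c) this follows from
\eqref{eq:compress}.

For $s\in\TT$ write $P^\dagger(k,\zeta)=\overline{P(\bar k+s,\bar\zeta)}$.
Consider $P_0\otimes P_0^\dagger-zP_1\otimes P_1^\dagger T$, and divide its two
mixed block rows by $\zeta$. The resulting block rows are
\begin{equation}\label{eq:tensor}
\begin{aligned}
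&R_1\otimes R_1^\dagger-\zeta^2z\,S_1\otimes S_1^\dagger\,T,&\qquad
&R_1\otimes S_2^\dagger-z\,S_1\otimes R_2^\dagger\,T,\\
&S_2\otimes R_1^\dagger-z\,R_2\otimes S_1^\dagger\,T,&
&\zeta^2S_2\otimes S_2^\dagger-z\,R_2\otimes R_2^\dagger\,T .
\end{aligned}
\end{equation}
This is the Fourier transform of a banded operator $\cL$ of range two, which is
polynomial in $\zeta$ and smooth in $s$.

At $\zeta=0$ nothing depends on $k$, so $\cL$ is block diagonal, with blocks
$\sfb(e(x+n\alpha))$. There $(R_1\Xi,R_2\Xi)$ are coordinates. In these
coordinates, the diagonal blocks $S_{11},S_{22}$ of $\binom{S_1}{S_2}$ are
$V_+,V_-$ in cases (a) and (b), and both equal $-\frac w3\sigma_3$ in case (c).
By \eqref{eq:tensor}, $\sfb(y)$ is block triangular with diagonal blocks
\begin{equation}\label{eq:blocks}
I,\qquad -yI,\qquad I\otimes\bar S_{22}-yS_{11}\otimes I,\qquad
S_{22}\otimes I-yI\otimes\bar S_{11},
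\end{equation}
and the last two do not couple to each other. So the nonzero roots of
$\det\sfb$ are the quotients of eigenvalues of $S_{11}$ and their conjugates.
In cases (a) and (c) they are all tame.

\begin{lemm}\label{lem:gap}
The operator $\cL$ has a gap for all $\zeta\in Z$ and $s\in\TT$. At $\zeta=0$
we have $\Lambda=\int_\TT\log|\det\sfb(e(x))|\,dx$.
\end{lemm}

\begin{proof}
Let $\zeta\neq0$. By Assumption \ref{ass:gap}, concavity in $j$ and
\eqref{eq:J1}, there is $\eta_0>0$ such that
$\Phi_{H-E}(\epsilon,\eta)=L^m(\epsilon)$ for all $\epsilon$ and all
$|\eta|<\eta_0$. Hence the right side of \eqref{eq:J2} for the pencil
\eqref{eq:pencil} does not depend on $\eta$ in this range. As $\hat L^j$ is
concave in $j$, it is determined by that Legendre transform. So each
$\hat L^j(\eta)$ is constant near $\eta=0$. This says that
$\int\log|\det P_1(k+i\eta)|\,dk$ and all Lyapunov exponents of
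$P_1^{-1}P_0(\cdot+i\eta)$ are constant. The same holds for $P^\dagger$, since
$\bar E\in\Omega$.

The exponents of a tensor product are the pairwise sums of the exponents of the
factors. By \eqref{eq:J2}, $\Phi_\cL(0,\eta)$ is therefore finite and constant
near $\eta=0$. In \eqref{eq:J1} this forces the maximum at $\eta=0$ to be
attained only at the middle index, which is the gap. For $\zeta=0$ we have
$\Phi_\cL(0,\eta)=\int\log|\det\sfb|$ for all $\eta$, and the same conclusion
follows.
\end{proof}

Thus Subsection \ref{sec:LDT} applies to $\cL$ on compact subsets of $Z$,
uniformly in $s$. In the next two subsections, $\Lambda(\zeta)$ and
$\sD_J(\zeta)$ refer to $\cL$ at the phase $x=0$. We write all arguments for
large positive $n$, negative $n$ being identical.

\subsection{Absence of resonances at infinite energy}

\begin{lemm}\label{lem:inf}
Let $J\subset[n/4,2n]$ with $|J|\ge n^{3/4}$. There is $\zeta\in\{0,n^{-6}\}$
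such that $\sD_J(\zeta)\le o(|J|)$ as $n\to\infty$, uniformly in $J$ and $s$.
\end{lemm}

\begin{proof}
Since $\det\cL_J$ is an entry of $\cA_J$ up to sign, it suffices to bound it
from below. The points $y_j=e(j\alpha)$, $j\in J$, are $cn^{-2}$-separated and
have discrepancy $O(|J|^{-c})$. Call $j$ \emph{resonant} if $y_j$ is within
$e^{-\sqrt j}$ of a root of $\det\sfb$. Truncate the logarithm at distance
$cn^{-2}$ from each root and apply Koksma's inequality. The truncation affects
boundedly many sites, and each of them costs $O(\sqrt n)$ if it is not
resonant. Hence
\begin{equation}\label{eq:koksma}
\sum_{j\in J\text{ not resonant}}\log|\det\sfb(y_j)|\ge|J|\Lambda(0)-o(|J|).
\end{equation}
If no site is resonant, this proves the lemma with $\zeta=0$.

For large $n$, a resonant site $j_*$ can occur only in case (b), and at a root
$y_*$ among $\pm(\lambda/\bar\lambda)^{\pm1}$. The square of every nonzero root
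is then within $Ce^{-\sqrt{j_*}}$ of $1$ or of $y_{j_*}^{\pm2}$. By the
Diophantine condition, all other $y_j$ have distance at least $cn^{-2}$ from
the roots. Since $V_+$ is diagonalizable, \eqref{eq:blocks} gives
$\|\sfb(y_j)^{-1}\|\le Cn^2$ for $j\ne j_*$.

Let $\sfb(y,\zeta)$ be the diagonal block of $\cL$, and let $\sfb_0(y,\zeta)$
be the same block with $D(k)$ replaced by $0$. Since $D$ has mean zero,
$\sfb-\sfb_0=O(\zeta^2)$. The off-diagonal blocks of $\cL$ are $O(\zeta)$. For
$D=0$, the eigenvalues of the pencil \eqref{eq:pencil} are
$z_a=(E-\mu_a+O(\zeta))/\lambda_a$ and $1/z_a^\dagger$. So the roots of
$\det\sfb_0(\cdot,\zeta)$ near the unit circle are
\[
\frac{z_a}{z_{a'}}=\frac{\lambda_{a'}}{\lambda_a}
\big(1+(\mu_{a'}-\mu_a)\zeta+O(\zeta^2)\big)
\]
and their images under $\dagger$. By (b), those starting at $y_*$ move with
nonzero speed. Hence $\det\sfb_0(y_*,\zeta)\asymp|\zeta|^{p}$, where $p$ is the
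multiplicity of $y_*$. By \eqref{eq:blocks}, $p=\dim\ker\sfb(y_*)$. Thus $p$
singular values of $\sfb_0(y_*,\zeta)$ are $O(\zeta)$, and their product is
comparable to $|\zeta|^p$. It follows that
$\|\sfb_0(y_*,\zeta)^{-1}\|\le C/|\zeta|$.

Take $\zeta=n^{-6}$. Then $\|\sfb(y_j,\zeta)^{-1}\|$ is $O(n^6)$ for $j=j_*$
and $O(n^2)$ otherwise. Factor out the block diagonal of $\cL_J$, leaving
$I+\mathcal R$. The banded matrix $\mathcal R$ has zero diagonal blocks, and
its entries are $O(1)$ in row $j_*$ and $O(n^{-4})$ elsewhere. Therefore
$\|\mathcal R^2\|=O(n^{-4})$ and $\log|\det(I+\mathcal R)|=o(|J|)$. The block
at $j_*$ contributes at least $-C\log n$ to $\log|\det\cL_J|$. Each other block
contributes $\log|\det\sfb(y_j)|+O(n^{-4})$. The lemma follows from
\eqref{eq:koksma} and the continuity of $\Lambda$.
\end{proof}

\subsection{Propagating resonances}
For $\mathcal S\subset\CC$, let $\mathcal H(\mathcal S)$ be the infimum of the
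sums of the radii of discs covering $\mathcal S$. This set function is
subadditive, and a disc of radius $r$ has $\mathcal H=r$. We use Cartan's
minimum modulus theorem \cite[Lecture 11, Theorem 4]{Le}. Suppose $\varphi$ is
holomorphic, $\log|\varphi|\le\Gamma$ on $\DD(\zeta_1,2eR)$, and
$\log|\varphi(\zeta_1)|=\Gamma-h$. Then, for small $\beta>0$,
\begin{equation}\label{eq:cartan}
\log|\varphi|\ge\Gamma-Ch\log(1/\beta)
\end{equation}
on $\DD(\zeta_1,R)$ outside a set with $\mathcal H\le\beta R$.

\begin{prop}\label{prop:rare}
Let $Z_0\subset Z$ be compact and $c_1,c_2>0$. For large $n$, every $s$, and
every $J\subset[n/2,3n/2]$ with $c_2n\le|J|\le n/10$,
\[
\mathcal H\{\zeta\in Z_0:\sD_J(\zeta)\ge c_1|J|\}\le\exp(-(\log n)^{2/\tau}).
\]
\end{prop}

\begin{proof}
Enlarge $Z_0$ so that it is connected and contains $0$. Take the constants of
Subsection \ref{sec:LDT} on a compact neighborhood of $Z_0$ in $Z$. We may
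assume $c_1\le c_0/3$. Put $\mathcal S_J=\{\sD_J\ge c_1|J|\}$ and
$r_t=e^{-t/4}$. Call a triple $(J,\zeta_0,t)$ \emph{bad} if $\zeta_0\in Z_0$
and
\[
\mathcal H(\mathcal S_J\cap\DD(\zeta_0,r_t))\ge e^{-2t}.
\]
Let $t_*$ be a large constant. Consider a bad triple with
$t_*\le t\le2(\log n)^{2/\tau}$ and $|J|\ge n^{3/4}$. The constants $c,C$ in
the next two steps do not depend on $t$ or $t_*$.

\emph{Step 1: the deficit spreads.} We claim that
\begin{equation}\label{eq:spread}
\sD_J\ge c|J|/t\qquad\text{on }\DD(\zeta_0,3r_t).
\end{equation}
Put $\Gamma=|J|(\Lambda(\zeta_0)+\omega(30r_t))+C|J|^{1-\tau}$. By Lemma
\ref{lem:LDT}, $\log\|\cA_J\|\le\Gamma$ on $\DD(\zeta_0,30r_t)$, and
$\log\|\cA_J\|\le\Gamma-c_1|J|$ on the part of $\mathcal S_J$ in this disc. Fix
$\zeta_1\in\DD(\zeta_0,3r_t)$, and let $\varphi$ be an entry of $\cA_J$ of
largest modulus at $\zeta_1$. If $\varphi(\zeta_1)=0$, the deficit is infinite.
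Otherwise apply \eqref{eq:cartan} with $R=4r_t$ and $\beta=e^{-3t}$. The
exceptional set cannot cover $\mathcal S_J\cap\DD(\zeta_0,r_t)$, so
$h\ge c|J|/t$. Consequently
\[
\sD_J(\zeta_1)\ge c|J|/t-2|J|\omega(30r_t)-C|J|^{1-\tau}.
\]
Now $t\,\omega(30r_t)\to0$ as $t\to\infty$, and $t|J|^{-\tau}\to0$ as
$n\to\infty$. This proves \eqref{eq:spread}.

\emph{Step 2: the full rate is restored.} Let $\zeta_1\in Z_0$ with
$|\zeta_1-\zeta_0|\le2r_t$. Put $\ell=\lfloor|J|/(Ct)\rfloor$ with a large
constant $C$. By \eqref{eq:spread} and Lemma \ref{lem:renew}, the disc
$\DD(\zeta_1,r_t)$ is covered by $O(t)$ sets $\mathcal S_{J'}$, where
$|J'|=3\ell$ and $J'$ meets $J$. For one of them,
\[
\mathcal H(\mathcal S_{J'}\cap\DD(\zeta_1,r_t))\ge cr_t/t\ge e^{-t}.
\]
Hence both $(J',\zeta_1,t)$ and $(J',\zeta_1,t/2)$ are bad. Moreover
$c|J|/t\le|J'|\le|J|/2$.

\emph{Step 3: iteration.} Suppose the proposition fails. Choose $t_0=2^pt_*$
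between $(\log n)^{2/\tau}$ and twice that number. Since $Z_0$ is covered by
$O(e^{t_0/2})$ discs of radius $r_{t_0}$ centered in $Z_0$, some triple
$(J,\zeta_0,t_0)$ is bad. Apply Step 2 $p$ times, halving $t$ each time. Then
keep $t=t_*$ and move the center through $Z_0$ to $0$, in a number of steps
that does not depend on $n$.

Altogether the length of the interval shrinks by a factor
$\exp O((\log\log n)^2)=n^{o(1)}$, so it stays above $n^{3/4}$. All intervals
stay within distance $|J|$ of the first one, and hence inside $[n/4,2n]$. For
the last interval $J_*$, \eqref{eq:spread} gives $\sD_{J_*}\ge c|J_*|/t_*$ on a
fixed disc about $0$. This contradicts Lemma \ref{lem:inf}.
\end{proof}

\subsection{Almost sure Anderson localization}

\begin{proof}[Proof of Theorem \ref{theo:crit}]
By Assumption \ref{ass:gap}, Subsection \ref{sec:LDT} also applies to $H-E$ for
$E$ in a complex neighborhood of $I$. Choose $g$ and $\tau$ valid for both
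$H-E$ and $\cL$. Let $N=\lfloor c_2n\rfloor$ with $c_2$ small. For a solution
of $H(\vartheta)\psi=E\psi$ with $E\in I$, put $Y_j=(\psi_j,\psi_{j-1})$ and
$Y_*=\max_{|j|\le2n}|Y_j|$. We examine when the inequality
\begin{equation}\label{eq:twopoint}
|Y_0|\,|Y_n|\le e^{-gN/4}\,Y_*^2
\end{equation}
can fail. Suppose that it does. Then both $|Y_0|$ and $|Y_n|$ exceed
$e^{-gN/4}Y_*$.

\emph{Two quasimodes.} Let $n'\in\{0,n\}$. By Lemma \ref{lem:LDT}(iii), if
$c_2$ is small there is $1\le j\le n/10$ such that both intervals of length
$2N$ centered at $n'\pm j$ have deficit $O(N^{1-\tau})$ for $H-E$. Lemma
\ref{lem:bump} gives $|Y_{n'\pm j}|\le e^{-gN/2}Y_*$. Restrict $\psi$ to
$[n'-j,n'+j)$ and normalize. This yields a unit vector $\psi^{n'}$, supported
within $n/10$ of $n'$, with
\begin{equation}\label{eq:quasimode}
\|(H(\vartheta)-E)\psi^{n'}\|\le Ce^{-gN/4}.
\end{equation}

\emph{Removing the phase.} Let $\Xi^0,\Xi^n$ be the corresponding approximate
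solutions of \eqref{eq:pencil}, and set
$X(k)=\Xi^n(k)\otimes\overline{\Xi^0(k+s)}$. The trigonometric polynomial
$|\Xi^0|^2$ has degree less than $n$. So the average of $\|X\|^2$ over
$s\in\frac1n\ZZ/\ZZ$ is $\|\Xi^0\|^2\|\Xi^n\|^2$, and we can choose such an $s$
with $\|X\|\ge c$. In the product of the two equations the phase cancels,
because $z\bar z=1$. Hence $\|\cL X\|\le C\sqrt n\,e^{-gN/4}$ for the operator
$\cL$ at phase $x=0$.

The Fourier coefficients of $X$ are supported within $n/5$ of $n$. Apply Lemma
\ref{lem:bump} to $\cL$ at a site where their companion vector is largest. We
obtain an interval $J\subset[n/2,3n/2]$ of length $2N$ with
\begin{equation}\label{eq:resonant}
\sD_J(\zeta)\ge2c_1|J|,\qquad c_1=g/20 .
\end{equation}
Let $\mathcal E_n$ be the set of $E\in I$ for which \eqref{eq:resonant} holds
for one of these $O(n^2)$ pairs $(J,s)$. It does not depend on $\vartheta$.

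\emph{Exceptional energies.} Divide the range of $\zeta$ into boundedly many
intervals on which $\Lambda$ varies by less than $c_1/4$. The squared
Hilbert-Schmidt norm of $\cA_J$ is a polynomial of degree $O(n)$ in real
$\zeta$. So the set \eqref{eq:resonant} is covered by $O(n)$ intervals on which
$\sD_J\ge c_1|J|$. By Proposition \ref{prop:rare}, $\mathcal E_n$ is covered by
$O(n^3)$ intervals of length
\[
h_n=C\exp(-(\log n)^{2/\tau}).
\]
Hence $\mathcal E=\limsup_{|n|\to\infty}\mathcal E_n$ has Hausdorff dimension
zero. For $E\notin\mathcal E$, \eqref{eq:twopoint} holds for all large $|n|$.
A nonzero solution has $Y_0\ne0$, so this proves Definition \ref{def:loc}(i).

\emph{Exceptional phases.} Let
$\nu(\cdot)=\int\tr 1_{(\cdot)}(H(\vartheta))(0,0)\,d\vartheta$ be the density
of states. It is the weak limit of those of the rational approximants, since
their moments converge. For nonreal $E\in\Omega$, Lemma \ref{lem:jensen}
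therefore gives the Thouless formula $L^m(0)=\int\log|E-E'|\,d\nu(E')$.
Comparing the energies $E+ih$ and $E+2ih$ and using Lemma \ref{lem:LDT}(i), we
get $\nu([E-h,E+h])\le C\omega(h)$ for $E$ near $I$. So the
$h_n$-neighborhood $\mathcal E_n'$ of $\mathcal E_n$ satisfies
$\nu(\mathcal E_n')\le Cn^3e^{-c(\log n)^2}$.

If \eqref{eq:twopoint} fails at $\vartheta$ for some $E\in I$, then
\eqref{eq:quasimode} gives $\|1_{\mathcal E_n'}(H)\psi^0\|^2\ge\frac12$. Hence
$\sum_{|j|\le n}\tr1_{\mathcal E'_n}(H(\vartheta))(j,j)\ge\frac12$. By Markov's
inequality, such $\vartheta$ form a set of measure $O(n\,\nu(\mathcal E_n'))$,
which is summable. By the Borel-Cantelli lemma, for almost every $\vartheta$
and all large $|n|$, \eqref{eq:twopoint} holds for all $E\in I$ and all
solutions.

For these $\vartheta$, every polynomially bounded solution decays
exponentially. By Schnol's theorem the spectrum in $I$ is pure point. Summing
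\eqref{eq:twopoint} over an orthonormal basis of eigenfunctions and using
Bessel's inequality, we get
$\sum_\psi|\psi_0||\psi_n|\le C|n|e^{-gN/4}$. This is the dynamical bound for
$j=0$. The other sites follow by translating the phase.
\end{proof}

\section{Equal tunneling and continuous spectrum}\label{sec:cont}

For $\theta\in\{0,\frac12\}$, the Hamiltonian \eqref{eq:TM} is the direct sum
of $H_\pm=K\sigma_1\pm wM$, and $I_\pm=\pm w+[-2,6]$.

\begin{theo}\label{theo:cont}
Consider the Timmel-Mele model with $\theta\in\{0,\frac12\}$ and any $w>0$. Let
$\alpha$ be irrational and $2\vartheta\notin\ZZ+\alpha\ZZ$. Then $H_\pm$ has no
eigenvalue in $I_\pm$. The projection $P_{\rm c}$ onto the continuous subspace
of $H(\vartheta)$ satisfies $\tr P_{\rm c}(n,n)\ge\frac12$ for every $n$.
\end{theo}

The identity has trace $4$ at each site, so at least one eighth of the states
are continuous. For each fixed $\vartheta\notin\frac12\ZZ$, localization thus
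fails at every coupling for all but countably many lengths. For large $w$ and
Diophantine $\alpha$ the spectrum also extends far outside the windows, so by
Theorem \ref{theo:equal} continuous and localized states coexist.

The proof adapts the Wronskian argument of Avila, Jitomirskaya and Marx
\cite{AJM}. Wang and Zhou \cite{WZ} used singular dual operators to obtain
mobility edges in other models.

\begin{proof}
We treat $H_+$. For $H_-$ replace $w$ by $-w$. Let $V_0,V_\pm$ and $D$ now
denote the $2\times2$ coefficients of $H_+$. As in \eqref{eq:pencil}, the
Fourier transform $\Psi\in L^2$ of an eigenvector with eigenvalue $E$ solves
$P_0\Psi=zP_1T\Psi$, with
\[
P_0=\begin{pmatrix}\bar f^\intercal(E-V_0-D(k))\\f^\intercal V_-\end{pmatrix},
\qquad
P_1=\begin{pmatrix}\bar f^\intercal V_+\\
f^\intercal(E-V_0-D(k+\alpha))\end{pmatrix}.
\]
Put $h(k)=E-w-2-4c_\theta\cos2\pi k$. Evaluating $P_1$ on the basis $u,f$ and
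using \eqref{eq:compress} gives $|\det P_1(k)|=c|h(k+\alpha)|$. Up to the order
of its rows, $P_0(k)$ is the complex conjugate of $P_1(k-\alpha)$. So
$|\det P_0(k)|=c|h(k)|$ with the same $c>0$. In particular the zero set of
$\Psi$ is invariant up to a null set, and $\Psi\neq0$ almost everywhere.

Since $\sigma_1M(-x)\sigma_1=M(x)$, the sequence $\sigma_1\psi_{-n}$ is an
eigenvector at phase $-\vartheta$. Its Fourier transform $\tilde\Psi$ solves
the same system with $\bar z$ in place of $z$. The Wronskian
$\mathcal W=\det(\Psi,\tilde\Psi)$ is integrable and satisfies
$\det P_0\,\mathcal W=\det P_1\,T\mathcal W$. Hence $|h\mathcal W|$ is
invariant under the rotation, and is constant.

If $E\in I_+$, then $h$ has a real zero and $1/h$ is not integrable. So
$\mathcal W=0$, and $\tilde\Psi=\varphi\Psi$ for a measurable function
$\varphi$ that is almost everywhere nonzero. The two systems give
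$\varphi(k+\alpha)=z^2\varphi(k)$. Thus $e(2\vartheta)$ is an eigenvalue of the
rotation, which means $2\vartheta\in\ZZ+\alpha\ZZ$. This was excluded.

By \eqref{eq:M}, there is a unit vector $\xi$ with
$M(\vartheta+n\alpha)\xi=\xi$. Then
\[
\|(H_\pm\mp w)(\delta_n\otimes\xi)\|^2=\|K\delta_n\|^2=3 .
\]
By Chebyshev's inequality, the spectral measure of $\delta_n\otimes\xi$ for
$H_\pm$ gives mass at least $\frac14$ to $\pm w+(-2,2)\subset I_\pm$. Adding
the two sectors proves the last claim.
\end{proof}

\section{A scalar example}\label{sec:scalar}

Let $v(x)=\sum_{|l|\le m}v_le(lx)$ be real-valued, with $m\ge1$ and
$v_m\neq0$. Let $L_1(E,\epsilon)$ be the Lyapunov exponent of
$H^v(x)=\Delta+v(x+n\alpha)$ at the phase $x+i\epsilon$.

\begin{theo}\label{theo:scalar}
For every Diophantine $\alpha$, the family $H^v(x)$ is localized on every
compact subset of $\{E\in\RR:L_1(E,0)>0\}$.
\end{theo}

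\begin{proof}
Consider \eqref{eq:general} with the Diophantine frequency $m\alpha$, and with
\[
B=\diag(e(-a\alpha))_{a},\qquad V(y)_{ab}=\sum_{l=0,\pm1}v_{b-a+lm}\,e(ly),
\qquad0\le a,b<m .
\]
Put $x_j=x+j/m$. The map
\[
(\psi^{(j)})_{0\le j<m}\longmapsto
\Big(m^{-1/2}\sum_je(a(x_j+n\alpha))\,\psi_n^{(j)}\Big)_{0\le a<m}
\]
acts site by site and intertwines $\bigoplus_jH^v(x_j)$ with $H(mx)$. It is
unitary for real $x$ and boundedly invertible for complex $x$. So the Lyapunov
exponents of $H$ at height $m\epsilon$ are $\pm L_1(E,\epsilon)$, each with
multiplicity $m$. The matrix $V_+$ is triangular with constant diagonal $v_m$,
which gives Assumption \ref{ass:inf}(a).

Let $\Omega=\CC\setminus\{E\in\RR:L_1(E,0)=0\}$. This set is open and connected
with bounded complement, and $L_1(E,0)>0$ on it. For Assumption \ref{ass:gap}
it suffices to show that the convex function $L_1(E,\cdot)$ is minimal at $0$.
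For real $E$ it is even. For nonreal $E$ it equals $\Phi_{H^v-E}(\epsilon,0)$
by \eqref{eq:J1}. For real $k$, the determinants $F(\cdot,k)$ have no zeros in
a strip about $\TT$ that does not depend on $p/q$. Their winding numbers
vanish, as one sees by moving $E$ vertically to infinity. Hence $L_1(E,\cdot)$
is constant near $0$. Theorem \ref{theo:crit} now applies to $H$, and so to
each summand.
\end{proof}

\begin{thebibliography}{LWYZ}
\bibitem[AJM]{AJM} A. Avila, S. Jitomirskaya and C. Marx, \emph{Spectral theory
of extended Harper's model and a question by Erd\H os and Szekeres}, Invent.
Math. 210 (2017).
\bibitem[AJS]{AJS} A. Avila, S. Jitomirskaya and C. Sadel, \emph{Complex
one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014).
\bibitem[BGW]{BGW} S. Becker, L. Ge and J. Wittsten, \emph{Hofstadter
butterflies and metal/insulator transitions for moir\'e heterostructures},
arXiv:2206.11891.
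\bibitem[BG]{BG} J. Bourgain and M. Goldstein, \emph{On nonperturbative
localization with quasi-periodic potential}, Ann. of Math. 152 (2000).
\bibitem[CSZ]{CSZ} H. Cao, Y. Shi and Z. Zhang, \emph{Anderson localization and
H\"older continuity of the integrated density of states for analytic
quasiperiodic Schr\"odinger operators}, arXiv:2603.07180.
\bibitem[DK16]{DK16} P. Duarte and S. Klein, \emph{Lyapunov exponents of linear
cocycles: continuity via large deviations}, Atlantis Press, 2016.
\bibitem[DK19]{DK19} P. Duarte and S. Klein, \emph{Continuity, positivity and
simplicity of the Lyapunov exponents for quasi-periodic cocycles}, J. Eur.
Math. Soc. 21 (2019); numbering as in arXiv:1603.06851.
\bibitem[El]{El} L. H. Eliasson, \emph{Discrete one-dimensional quasi-periodic
Schr\"odinger operators with pure point spectrum}, Acta Math. 179 (1997).
\bibitem[GJ]{GJ} L. Ge and S. Jitomirskaya, \emph{Hidden subcriticality,
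symplectic structure, and universality of sharp arithmetic spectral results for
type I operators}, preprint, 2024.
\bibitem[GJYZ]{GJYZ} L. Ge, S. Jitomirskaya, J. You and Q. Zhou,
\emph{Multiplicative Jensen's formula and quantitative global theory of
one-frequency Schr\"odinger operators}, preprint, 2023.
\bibitem[GS]{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the
integrated density of states for quasi-periodic Schr\"odinger equations and
averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
\bibitem[Go]{Go} A. A. Gonchar, \emph{Quasianalytic classes of functions
connected with best approximations by rational functions}, Izv. Akad. Nauk
Armyan. SSR Ser. Mat. 6 (1971).
\bibitem[HS]{HS} R. Han and W. Schlag, \emph{Non-perturbative localization for
quasi-periodic Jacobi block matrices}, arXiv:2309.03423.
\bibitem[HSY]{HSY} R. Han, W. Schlag and F. Yang, \emph{Cantor spectrum at a
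fixed Diophantine frequency}, arXiv:2611.31904.
\bibitem[He]{He} M. Herman, \emph{Une m\'ethode pour minorer les exposants de
Lyapounov}, Comment. Math. Helv. 58 (1983).
\bibitem[J]{J} S. Jitomirskaya, \emph{Metal-insulator transition for the almost
Mathieu operator}, Ann. of Math. 150 (1999).
\bibitem[JS]{JS} S. Jitomirskaya and B. Simon, \emph{Operators with singular
continuous spectrum III}, Comm. Math. Phys. 165 (1994).
\bibitem[K]{K} S. Klein, \emph{Anderson localization for one-frequency
quasi-periodic block Jacobi operators}, J. Funct. Anal. 273 (2017).
\bibitem[Le]{Le} B. Ya. Levin, \emph{Lectures on entire functions}, Amer. Math.
Soc., 1996.
\bibitem[LWYZ]{LWYZ} X. Li, Z. Wang, J. You and Q. Zhou, \emph{Transfer
operators, canonical center dynamics, and spectral applications for long-range
operators}, arXiv:2606.29154.
\bibitem[TM]{TM} A. Timmel and E. J. Mele, \emph{Dirac-Harper theory for
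one-dimensional moir\'e superlattices}, Phys. Rev. Lett. 125 (2020).
\bibitem[WYZ]{WYZ} Z. Wang, J. You and Q. Zhou, \emph{Anderson localization of
long-range quasi-periodic operators via dynamical rigidity}, arXiv:2603.10649.
\bibitem[WZ]{WZ} Y. Wang and Q. Zhou, \emph{Exact new mobility edges},
arXiv:2501.17523.
\end{thebibliography}

\end{document}
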